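# Scaling limits of critical parked clusters and rewired stable trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cars arrive on the vertices of a random tree and drive towards the root until they find a free spot. At the critical point, we determine the scaling limit of a cluster of parked cars conditioned to have exactly $N$ vertices, jointly with its mass measure and its flux of cars. The limits form a family indexed by $\alpha\in(1,2]$, with distances of order $N^{(\alpha+1)/(2\alpha)}$ and fluxes of order $N^{1/\alpha}$. Finite third moments give $\alpha=2$, and tails $k^{-\gamma}$ with $\gamma\in(3,4)$ give $\alpha=\gamma-2$. We construct the limits from the $\alpha$-stable trees. For $\alpha=2$ we obtain the Brownian growth-fragmentation tree conditioned on its volume, as conjectured by Contat and Curien.

## 1 Introduction

Parking on a critical random tree has a phase transition, found by Lackner and Panholzer [16] and located in increasing generality in [15, 11]. Contat and Curien [9] coupled parking on Cayley trees with a frozen Erdős–Rényi graph, which gives the sizes of the critical clusters. Their geometry was left as a conjecture [9, Conjecture 1]. Contat [8] extended the coupling to arbitrary degrees and arrivals in order to reach the universality classes of the model, and predicted new classes when a third moment is infinite. We use this coupling to obtain the geometry of the clusters, both in the generic class and in the heavy-tailed ones.

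**Nearly parked trees.** Take a finite rooted plane tree in which the vertex $v$ has $k_v$ children and receives $a_v$ cars. Each car stops at the first free vertex on its way to the root. The number $\varphi(v)$ of cars visiting $v$ does not depend on the order of arrival, since
$$\varphi(v)=a_v+\sum_{u\text{ child of }v}(\varphi(u)-1)^+ .$$
We call $\varphi$ the *flux*. The tree is *filled* if $\varphi\geq1$ away from the root, and *nearly parked* if moreover $\varphi=0$ at the root. In any parking configuration, cutting the edge below each empty vertex leaves nearly parked trees, except possibly at the root. These are the clusters.

Let $(K,A)$ have law $\pi$ on $\mathbb Z_+^2$, with $\mathbb EK=\mathbb EA=m>0$. Give a filled tree the weight
$$w(\mathfrak t)=\prod_{v}\pi(k_v,a_v)\,m^{-k_v},$$
and let $P_N$ be a nearly parked tree with $N$ vertices, sampled proportionally to $w$. Put
$$\rho=\frac{\mathbb E[KA]}m,\qquad r_+^2=\frac{\mathbb E[A(A-1)]}m,\qquad r_-^2=\frac{\mathbb E[K(K-1)]}m,\qquad \Delta=r_+K+r_-A .$$
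We say that $(H_\alpha)$ holds if:

- (non-degeneracy) $r_\pm>0$, $\mathbb P(K+A\geq3)>0$ and $\pi(1,1)>0$;
- (criticality) $\rho+r_+r_-=1$;
- (tail) either $\alpha=2$ and $\mathbb E\Delta^3<\infty$, or $\alpha\in(1,2)$ and $\mathbb P(\Delta>x)\sim Cx^{-1-\alpha}$ with $C>0$.

**Scaling limits.** We use the Polish topology of [4] on compact rooted measured spaces decorated by an upper semicontinuous function $g\geq0$. Two such objects are close if, in some common embedding, their roots are close, their measures are Prokhorov-close, and their hypographs $\{(x,y):0\leq y\leq g(x)\}$ are Hausdorff-close. Write $d$ for the graph distance on $P_N$ and $\mu_N$ for its uniform probability measure.

**Theorem 1.** *For each $\alpha\in(1,2]$ there is a random compact decorated measured real tree $\mathcal P_\alpha$ with the following property. For every $\pi$ satisfying $(H_\alpha)$ there are $c_\pi,c'_\pi>0$ such that*
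$$\Big(P_N,\ \frac{d}{c_\pi N^{\beta}},\ \frac{\varphi}{c'_\pi N^{1/\alpha}},\ \mu_N\Big)\xrightarrow[N\to\infty]{(d)}\mathcal P_\alpha,\qquad \beta=\frac{\alpha+1}{2\alpha}.$$
*Almost surely, $\mathcal P_\alpha$ is not a point and its decoration is not identically zero.*

**Rewiring a stable tree.** Let $(\mathcal S,\mu)$ be the stable tree of unit mass with branching mechanism $\psi(u)=u^\alpha$, see [14]. As in [2], throw Poisson marks on its skeleton, with intensity length $\otimes\,\mathrm dt$, where $t>0$ is the *value* of the mark. Give each mark an independent fair orientation.

Follow the geodesic from $v$ to $x$, looking only at marks of value at most $\lambda$. A *record* is a mark whose value is smaller than all earlier ones. Let $I_\lambda(v,x)$ be the indicator that all records point towards $v$. Let $n_\lambda(v,x)$ be the distance from $v$ to the first mark, or to $x$ if there is none.

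**Theorem 2.** *Let $(x_i)$ be i.i.d. with law $\mu$. As $\lambda\to\infty$, the integrals*
$$\int \frac{I_\lambda(v,x_i)}{\sqrt{n_\lambda(v,x_i)}}\,\mu(\mathrm dv)\qquad\text{and}\qquad\int \frac{I_\lambda(v,x_i)\,(1-I_\lambda(v,x_j))}{\sqrt{n_\lambda(v,x_i)}}\,\mu(\mathrm dv)$$
*converge in $L^1$. For an i.i.d. sample in $\mathcal P_\alpha$, consider the height of the $i$th point and its distance to its common ancestor with the $j$th point. These quantities have the same joint law as the above limits.*

Let $\mathcal G_\varepsilon$ be the Brownian growth-fragmentation tree $\mathcal T_{3/2}$ of [4, 10], started from the label $\varepsilon$. Its distances, labels and masses scale as $\varepsilon^{3/2}$, $\varepsilon$ and $\varepsilon^2$.

**Theorem 3.** *Condition $\mathcal G_\varepsilon$ to have mass larger than $1$, then rescale it to unit mass. As $\varepsilon\to0$, the result converges in law to $\mathcal P_2$, up to deterministic factors on distances and labels.*

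In this sense, $\mathcal P_2$ is the growth-fragmentation tree started from $0$ and conditioned to have volume $1$. When $K$ and $A$ are independent Poisson$(1/2)$ variables, $P_N$ is the uniform nearly parked Cayley tree. Theorems 1 and 3 therefore prove [9, Conjecture 1].

**Parking on Bienaymé–Galton–Watson trees.** Consider a critical tree whose offspring variable $B$ has variance $\Sigma^2\in(0,\infty)$. Let the arrivals be i.i.d. copies of $A$, independent of the tree, with mean $m<1$ and $\mathbb P(A=1)>0$. Parking is critical when $(1-m)^2=\Sigma^2\,\mathbb E[A(A-1)]$, and the root is then empty with probability $1-m$ [11, Theorem 1].

Summing over the empty children of each vertex shows that the cluster of the root equals a given nearly parked tree $\mathfrak t$ with probability $w(\mathfrak t)$, where $K\sim\mathrm{Bin}(B,m)$ is independent of $A$. This $\pi$ is critical, which gives the following.

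**Corollary.** *In critical parking, condition the root to be empty and its cluster to have size $N$.*

1. *If $B$ and $A$ have finite third moments, the rescaled cluster converges to $\mathcal P_2$.*
2. *Let $\gamma\in(3,4)$. If $k^\gamma\mathbb P(B=k)$ and $k^\gamma\mathbb P(A=k)$ have finite limits, not both zero, it converges to $\mathcal P_{\gamma-2}$. Its height is of order $N^{(\gamma-1)/(2\gamma-4)}$ and its maximal flux is of order $N^{1/(\gamma-2)}$.*

In particular, heavy-tailed degrees and heavy-tailed arrivals produce the same geometry.

A one-parameter family of limits was predicted in [11], and Chen [7] found the enumerative exponents for geometric offspring. The closest limit theorems are those of [4, Section 8.3] and, for bounded degrees and arrivals, [10]. They concern trees of free size whose root flux tends to infinity. Here the size is fixed, the root flux is zero, and no boundedness or analyticity is assumed. We use [10] only for Theorem 3.

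Below, $c$ and $C$ denote positive constants depending only on $\pi$, and $N$ is large.

## 2 Rewiring and records

### 2.1 The oriented tree

We recall the coupling of [9, 8], restricted to one cluster. See also [13] for a planar version.

Give a labelled vertex $v$ a list of $k_v$ *in-legs*, the slots for its children, and a list of $a_v$ *out-legs*, its cars. Assume $\sum a_v=N-1\leq\sum k_v$, so that some in-legs may stay unused. Order the cars, and let $X_j$ be the vertex of the $j$th car. Consider the sequences $(Y_j)$ of distinct in-legs such that, starting from singletons, step $j$ merges two *different* clusters, that of $X_j$ and that of $Y_j$. Such a sequence codes two objects.

- Drawing the edges $X_j\to Y_j$ gives an *oriented tree*.
- Parking car $j$ at the root of its cluster, then attaching this root to $Y_j$, gives a nearly parked tree.

Both codings are bijective. To invert the second, park the cars in order and read the in-leg to which each parking spot is attached.

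In a rooted oriented tree, a vertex has type $+$ if the edge to its parent points to the parent, and type $-$ otherwise. Let $\mathcal T$ be the following two-type tree, which is the local limit found in [8].

- The numbers of legs at the root have law $\pi$.
- At a vertex of type $+$ they have law $a\pi(k,a)/m$, and a uniform out-leg leads to the parent.
- At a vertex of type $-$ they have law $k\pi(k,a)/m$, and a uniform in-leg leads to the parent.
- All other in-legs carry children of type $+$, and all other out-legs carry children of type $-$.

Write $\mathcal T_\pm$ for the tree started from type $\pm$. The mean matrix
$$M=\begin{pmatrix}\rho&r_+^2\\ r_-^2&\rho\end{pmatrix}$$
has Perron eigenvalue $1$, right eigenvector $r=(r_+,r_-)$ and left eigenvector $l=(r_-,r_+)$. These trees are thus finite.

The bijection preserves the degrees, and rooted trees with numbered legs have no symmetries. Hence
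$$w(\text{nearly parked trees of size }N)=\mathbb P(|\mathcal T|=N)/N. \tag{1}$$
Moreover, $P_N$ is obtained from $\tau_N$, the tree $\mathcal T$ conditioned to have size $N$, by rewiring its edges in a uniform order. The root $x_0$ of $\tau_N$ is a uniform vertex.

### 2.2 Reading the genealogy

Give the edges of $\tau_N$ i.i.d. exponential *marks* $t_e$ of mean $h$, a scale fixed in (3). The cars arrive in *decreasing* order of their marks. Deleting the edges of mark at most $\lambda$ splits $\tau_N$ into *$\lambda$-pieces*. These are the clusters formed by the cars of mark larger than $\lambda$, so they are also connected in $P_N$. Let $Q_\lambda(x)$ be the piece containing $x$, and $R_\lambda(x)$ its root in $P_N$.

The ancestor relation $\preceq$, the common ancestor $x\wedge x'$, the height $H(x)$ and the set $D(v)=\{x:v\preceq x\}$ always refer to $P_N$. Put $D_t(v)=D(v)\cap Q_t(v)$. *Paths* are taken in $\tau_N$. A record of a path is an edge whose mark is smaller than all earlier ones. Records already underlie the first moment computations of [9].

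**Lemma 1.**

1. *We have $v\preceq x$ if and only if all records of the path from $v$ to $x$ point towards $v$.*
2. *The car $e$, with tail $X_e$, visits $v$ if and only if $X_e\in D_{t_e}(v)$.*
3. *Whether $x\wedge x'\in Q_s(x)$ is determined by the sequence of values and orientations of the marks at most $s$ on the path from $x$ to $x'$.*

*Proof.* (1) We use induction on the size. The edge $X\to Y$ of smallest mark is rewired last, by grafting the parked tree of the side of $X$ on $Y$. If $v$ and $x$ are on the same side, the induction hypothesis applies. Otherwise this edge is the last record of the path. If $v$ is on the side of $X$, the edge points away from $v$ and $v\not\preceq x$. If $v$ is on the side of $Y$, it points towards $v$, and $v\preceq x$ is equivalent to $v\preceq Y$.

(2) A car visits exactly the ancestors of its arrival vertex in the current cluster.

(3) Let $X\to Y$ have the smallest mark of the path, with $x$ on the side of $X$, say. This car grafts the cluster of $x$ on $Y$, so $x\wedge x'=Y\wedge x'$. Iterate until the remaining path has no mark at most $s$. ∎

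Along the path from $v$ to $x$, of length $n$, let $\sigma_k=+$ if the $k$th edge points towards $v$, and $\sigma_k=-$ otherwise. The $k$th edge is a record with probability $1/k$, independently over $k$. Therefore
$$\omega(v,x):=\mathbb P(v\preceq x\mid\tau_N)=\prod_{k=1}^n\Big(1-\frac{\mathbf 1_{\sigma_k=-}}k\Big).\tag{2}$$
We shall also use that the records of a path are independent of its smallest mark.

## 3 Estimates on the oriented tree

Multitype trees have been studied in [17, 6, 1]. We need local estimates under $(H_\alpha)$ alone, and we prove them directly.

### 3.1 Scales

A tree of type $\sigma$, and a leg carrying it, have *load* $r_\sigma$. Put
$$G(u)=\mathbb E\big[(1-ur_+)^K(1-ur_-)^A\big],\qquad \Psi(u)=\frac{G'(0)+uG''(0)-G'(u)}{G''(0)} .$$
Criticality gives $G''(0)=m\,(l\cdot r)$. There is $c_1>0$ such that $\Psi^{(j)}(u)\sim c_1\psi^{(j)}(u)$ as $u\to0$, for $j\leq2$ if $\alpha=2$ and for all $j$ if $\alpha<2$. In the latter case, use $|G^{(j+1)}(u)|\sim\mathbb E[\Delta^{j+1}e^{-u\Delta}]$ for $j\geq2$. Define $b\asymp N^{1/\alpha}$ and $h\asymp N^{1-1/\alpha}$ by
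$$h=\frac{b^{\alpha-1}}{c_1},\qquad bh=\frac{l\cdot r}{r_++r_-}\,N.\tag{3}$$

Let $|\mathcal T_\sigma^\lambda|$ count the vertices of $\mathcal T_\sigma$ joined to the parent of its root by edges of mark larger than $\lambda$.

**Lemma 2.** *Let $q_\sigma=1-\mathbb E\exp(-|\mathcal T^\lambda_\sigma|/n)$. For $n\geq1$ and $0\leq\lambda\leq h$,*
$$q_\sigma\geq c\min\big(n^{-1/\alpha},\,h/(\lambda n)\big).$$
*For $\lambda=0$ and $n=N/\theta$ with $\theta>0$ fixed, $q_\sigma\sim r_\sigma\theta^{1/\alpha}/b$.*

*Proof.* Let $f$ be the vector of offspring generating functions and $z=e^{-1/n}$. Then $e^{\lambda/h}q=1-zf(1-q)$. Multiplying by $l$ gives
$$(e^{\lambda/h}-1)\,l\cdot q+\mathcal R(q)=(1-z)\,l\cdot f(1-q),\qquad \mathcal R(q):=l\cdot\big(f(1-q)-1+Mq\big).$$
The function $\mathcal R$ is coordinatewise increasing and $\mathcal R(ur)=(l\cdot r)\Psi(u)$, so $\mathcal R(q)\leq C|q|^\alpha$. The right-hand side is at least $c/n$. Also $q_+\asymp q_-$, because $M$ has positive entries. This proves the lower bound.

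For $\lambda=0$ the identity gives $1-z=o(|q|)$. Hence $q-Mq=o(|q|)$, so $q=u(r+o(1))$ for some $u\to0$. Then $(l\cdot r)c_1u^\alpha\sim(r_++r_-)\theta/N$, and (3) concludes. ∎

### 3.2 Skeletons and side forests

Sample $p$ uniform vertices of $\tau_N$. The *skeleton* $\mathfrak s$ is the subtree spanned by them and $x_0$, together with the legs of its vertices. Its unused legs carry the *side trees*. By the definition of $\mathcal T$,
$$\mathbb P(\text{skeleton }\mathfrak s,\ \text{side trees}\in\cdot)=\frac{\varpi(\mathfrak s)\ \mathbb P(\text{side trees}\in\cdot\,,\ F=N-|\mathfrak s|)}{N^p\,\mathbb P(|\mathcal T|=N)},\tag{4}$$
where $\varpi(\mathfrak s)=m^{1-|\mathfrak s|}\prod_{v\in\mathfrak s}\pi(k_v,a_v)$. On the right, the side trees are independent copies of $\mathcal T_\pm$, and $F$ is their total size. We write $L$ for their total load.

Summing $\varpi$ along a path gives a product of entries of $M$. Now $M_{\sigma\sigma'}r_{\sigma'}/r_\sigma$ equals $\rho$ if $\sigma=\sigma'$, and $1-\rho$ otherwise. So, up to bounded factors, the weights of a path are those of a probability measure $\mathbf P$. Under $\mathbf P$, the orientations form the stationary symmetric Markov chain with these transitions, and the side loads at the vertices are conditionally independent. We write $\|\cdot\|_q$ for the norms under $\mathbf P$.

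Weighting each side leg of load $r_\sigma$ by $1-ur_\sigma$ turns $M$ into a matrix $M(u)\leq M$ with $lM(u)r=(l\cdot r)(1-\Psi'(u))$. Thus $M-M(u)=O(u^{\alpha-1})$, and the Perron eigenvalue of $M(u)$ is $1-\Psi'(u)(1+o(1))$. For a path of length $\ell$ and $0<u\leq1$, it follows that
$$\mathbf E\,e^{-uL}\leq Ce^{-c\ell u^{\alpha-1}},\qquad \mathbf E[1\wedge uL]\leq C(1+\ell)u^{\alpha-1}.\tag{5}$$
Similarly, the total weight of a vertex where at most three paths meet, with the factor $e^{-uL}$, is at most
$$C+C\,\mathbb E[\Delta^3e^{-u\Delta}]\leq Cu^{\alpha-2}.\tag{6}$$

Lemma 2 gives $\mathbb P(F\leq N)\leq Ce^{-cL/b}$. By (5), skeletons with more than $N/2$ vertices therefore carry an extra factor $e^{-cb}$. This beats every power of $N$, and we ignore such skeletons from now on.

Let $g_y$ be the density at time $y$ of the subordinator with Laplace exponent $\theta^{1/\alpha}$.

**Lemma 3.** *Consider independent trees of total load $L$ and total size $F$.*

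1. *$N\,\mathbb P(F=N-s)-g_{L/b}(1)\to0$, uniformly for $s=O(h)$ and $L/b$ in a compact subset of $(0,\infty)$.*
2. *$\mathbb P(F=n)\leq C\min(L^{-\alpha},\,Ln^{-1-1/\alpha})$.*
3. *If $\chi_i\in[0,1]$ is a function of the $i$th tree and its marks, with $\mathbb E\chi_i\leq1-u_i$, then*
$$\mathbb E\Big[\prod\chi_i\,;F=n\Big]\leq CLn^{-1-1/\alpha}e^{-\frac12\sum u_i}.$$

*Proof.* By Lemma 2 and Karamata's theorem, $\mathbb P(|\mathcal T_\sigma|>n)\sim C_\sigma n^{-1/\alpha}$. The sizes have span one since $\pi(1,1)>0$. Gnedenko's local limit theorem, applied to the trees of the more frequent type, gives (1) and the bound $CL^{-\alpha}$. Splitting the forest into two halves, we also get
$$\mathbb P(F=n)\leq CL^{-\alpha}e^{-cL/b}\qquad(n\leq N).\tag{7}$$

For the other bound in (2) we use a one-big-jump estimate, as in [12], and a bootstrap. Let $B_n=\max_{\sigma,\,j\leq n}j^{1+1/\alpha}\,\mathbb P(|\mathcal T_\sigma|=j)$. We claim that
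$$\mathbb P(F=n)\leq C(1+B_n)Ln^{-1-1/\alpha}.\tag{8}$$
We may assume $L\leq n^{1/\alpha}$. The event that some tree is larger than $n/6$ contributes at most $CB_nLn^{-1-1/\alpha}$. Otherwise, one half of the forest has size at least $n/2$ and no tree larger than $n/6$. By Chernoff's bound this has probability at most $(CLn^{-1/\alpha})^3$. The other half then has the required size with probability at most $CL^{-\alpha}$. As $3-\alpha\geq1$, (8) follows.

Marking one vertex gives $N\,\mathbb P(|\mathcal T_\sigma|=N)\leq C\sum_\ell\mathbf E\,\mathbb P(F=N-\ell-1)$. Use (8) when $L\leq\delta b$ and (7) otherwise. Since $\sum_\ell\mathbf Ee^{-cL/b}\leq Ch$, we obtain $B_N\leq C\delta(1+B_N)+C_\delta$. Taking $\delta$ small shows that $B_N$ is bounded.

For (3), split the trees into two groups in which the sums of the $u_i$ differ by at most one. One group has size at least $n/2$. Condition on the other group and apply (2). ∎

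Taking $\chi_i=e^{-(\text{size})/N}$ gives
$$\mathbb P(F=n)\leq\frac CN\,\frac Lb\,e^{-cL/b}\qquad(N/2\leq n\leq N).\tag{9}$$

### 3.3 Sampling

**Proposition 1.** *We have $\mathbb P(|\mathcal T|=N)\sim C/(bN)$. Fix $p$, $\lambda$ and $R$, and let $x_1,\dots,x_p$ be uniform vertices. The following converge jointly in law.*

1. *The tree spanned by $x_0,\dots,x_p$, with lengths divided by $h$ and with its oriented marks of value at most $\lambda$, converges to the same object in $\mathcal S$. Here $x_0$ corresponds to the root.*
2. *For each $i$, the first $R$ orientations seen from $x_i$ converge to the chain $(\sigma_k)$ started with $\mathbb P(\sigma_1=+)=\vartheta:=r_+/(r_++r_-)$. These chains are independent of each other and of the limit in (1).*

*Proof.* Fix a shape whose leaves are $x_0,\dots,x_p$. Give its $E$ edges the lengths $\lfloor hy_e\rfloor$, with $y_e>0$, and let $j_z$ be the number of children of the branch point $z$. If $\alpha=2$, we only consider binary shapes.

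Sum $\varpi(\mathfrak s)$ with side legs weighted by $1-\theta r_\sigma/b$. An edge contributes
$$M(\theta/b)^{\lfloor hy_e\rfloor-1}\longrightarrow e^{-y_e\psi'(\theta)}\,\frac{r\,l^{\mathsf T}}{l\cdot r}.$$
After contraction with $l$ and $r$, the root contributes $m(r_++r_-)$ and each other leaf contributes $r_++r_-$. A branch point with $j$ children contributes
$$|G^{(j+1)}(\theta/b)|/m\sim(l\cdot r)\,b^{j-1}h^{-1}|\psi^{(j)}(\theta)|.$$
Using (3), we obtain
$$\frac{b\,h^E}{m(r_++r_-)N^p}\sum_{\mathfrak s}\varpi(\mathfrak s)e^{-\theta L/b}\longrightarrow e^{-\psi'(\theta)\sum y_e}\prod_z|\psi^{(j_z)}(\theta)|=:\int e^{-\theta y}\,\Xi(\mathrm dy).\tag{10}$$
The measure $\Xi$ has no atom at $0$.

Let $\mathsf n(s)$ be the density of the total mass under the excursion measure of the stable tree. Let $f_s$ be the density of our shape and lengths in the tree of mass $s$. By [14, Sections 3.2–3.3], the limit in (10) equals $\int\mathsf n(s)s^pf_s\,e^{-s\psi(\theta)}\mathrm ds$. Inverting the Laplace transform and using scaling gives $\int g_y(1)\,\Xi(\mathrm dy)=\mathsf n(1)f_1$.

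For $p=1$, sum (4) over all skeletons. Lemma 3(1) and dominated convergence, justified by (9) and (5), yield
$$\mathbb P(|\mathcal T|=N)\sim m(r_++r_-)\,\mathsf n(1)/(bN).$$
For general $p$, it follows from (4), (10) and Lemma 3(1) that $h^E$ times the probability of our shape and lengths has lower limit at least $f_1$. Since $f_1$ is a probability density, the spanned tree converges.

The marks are independent of $\tau_N$ and converge to Poisson marks. Prescribing the orientation at a fixed interior position of an edge multiplies the limit (10) by $l_\sigma r_\sigma/(l\cdot r)=1/2$. Prescribing the first $R$ orientations from a leaf multiplies it by $r_{\sigma_1}/(r_++r_-)$ times the transition probabilities of the chain. The same lower limit argument gives the joint convergence. ∎

Three uniform vertices $v,v',x$ span a *tripod*. Its three arms join $v,v',x$ to a centre $z$ and have lengths $\ell_1,\ell_2,\ell_3\geq0$. Let $f\geq0$ be a function of the orientations. Combining (4), (5), (6), (9) and Cauchy–Schwarz, we get
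$$\mathbb E[f\,;\text{the path from $v$ to $x$ has length }\ell]\leq Ch^{-1}e^{-c\ell/h}\|f\|_2,\tag{11}$$
$$\mathbb E[f\,;\text{the arms have lengths }\ell_1,\ell_2,\ell_3]\leq Ch^{-3}e^{-c(\ell_1+\ell_2+\ell_3)/h}\|f\|_2.\tag{12}$$
In the last norm the three arms are independent.

## 4 Convergence of the distances

### 4.1 Typical points

For $k\geq2$, the logarithm of the $k$th factor in (2) is $(\sigma_k-1)/(2k)+O(k^{-2})$. We have $\mathbf E[\sigma_{k+1}\mid\sigma_k]=(2\rho-1)\sigma_k$ with $0<\rho<1$. So $\sum\sigma_k/k$ is a martingale with increments $O(1/k)$, up to a bounded convergent term. Azuma's inequality gives, for every $q<\infty$,
$$\Big\|\prod_{j<k\leq n}\Big(1-\frac{\mathbf 1_{\sigma_k=-}}k\Big)\Big\|_q\leq C_q\Big(\frac{1+j}{1+n}\Big)^{1/2}.\tag{13}$$
Moreover $\xi_n:=\sqrt{1+n}\,\prod_{k\leq n}(1-\mathbf 1_{\sigma_k=-}/k)$ converges in every $L^q$, to a limit which is positive when $\sigma_1=+$. Let $\kappa>0$ be the mean of this limit when $\mathbb P(\sigma_1=+)=\vartheta$. The scale of distances is
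$$\eta=\kappa N/\sqrt h=c_\pi N^\beta .$$

For $i=1,2$, the *outer half* of arm $i$ consists of its $\lceil\ell_i/2\rceil$ edges farthest from $z$. Let $S_i$ be its smallest mark, and $\omega_i$ the product (2) along it. Put $S=S_1\wedge S_2$.

**Lemma 4.** *For $1\leq\lambda\leq h$, we have $\mathbb P(v\preceq x,\ v'\preceq x,\ S>\lambda)\leq Ch^{-1}\lambda^{-3/2}$. In particular,*
$$\mathbb E\,\#\{\text{pairs of ancestors of $x$ lying in a common $\lambda$-piece}\}\leq C\eta^2\lambda^{-3/2}.\tag{14}$$

*Proof.* By symmetry assume $\ell_1\leq\ell_2$. Given the tripod, the probability is at most $\omega(v,x)\,\omega_2\,e^{-\lambda\ell_2/(2h)}$. By (12) and (13), its mean is at most
$$Ch^{-3}\sum_{\ell_3}\frac{e^{-c\ell_3/h}}{\sqrt{1+\ell_3}}\ \sum_{\ell_2}\sqrt{1+\ell_2}\;e^{-\lambda\ell_2/(2h)}\leq Ch^{-1}\lambda^{-3/2}.\qquad∎$$

**Proposition 2.** *The variables $H(x_i)/\eta$, $d(x_i,x_i\wedge x_j)/\eta$ and $d(x_i,R_s(x_i))/\eta$, for finitely many $i,j,s$, converge in law jointly with the data of Proposition 1. The limits are functions of the marked tree $\mathcal S$ and the sampled points. The first two are the limits in Theorem 2, and the first has positive mean.*

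*Proof.* Let $x,x'$ be sample points. Let $\mathcal F_\lambda$ be generated by $\tau_N$, $x$, $x'$ and the marks of value at most $\lambda$. Define $I_\lambda$ and $n_\lambda$ on $\tau_N$ as on $\mathcal S$. Let $y(v)$ be the last vertex of $Q_\lambda(v)$ on the path from $v$ to $x$. By Lemma 1,
$$\mathbf 1_{v\preceq x}=I_\lambda(v,x)\,\mathbf 1_{v\preceq y(v)}.$$
Let $J(v)$ be one of $1$, $\ 1-I_\lambda(v,x')$, or $\mathbf 1_{v\in Q_s(x)}$ with $s\leq\lambda$. Put $Y=\sum_{v\preceq x}J(v)$.

*Step 1: $Y$ is the required distance.* In the first and third cases this holds up to $1$. In the second, the error counts the vertices $v$ with $v\preceq x$, $v\not\preceq x'$ and $I_\lambda(v,x')=1$. The paths from such a $v$ to $x$ and to $x'$ must separate inside $Q_\lambda(v)$. So the arm of $v$ in the tripod $(v,x',x)$ has no mark at most $\lambda$, and all its records point to $v$. By (12) and (13), the mean error is at most
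$$\frac{CN}h\sum_\ell\frac{e^{-\lambda\ell/h}}{\sqrt{1+\ell}}\leq C\eta\lambda^{-1/2}.$$

*Step 2: $Y$ is close to its conditional mean.* Given $\mathcal F_\lambda$, the pieces contribute independently to $Y$. By (14),
$$\mathbb E(Y-Y^\lambda)^2\leq C\eta^2\lambda^{-3/2},\qquad Y^\lambda:=\mathbb E[Y\mid\mathcal F_\lambda]=\sum_vJ(v)I_\lambda(v,x)\,\omega(v,y(v)).$$

*Step 3: $Y^\lambda$ converges.* With $n=n_\lambda(v,x)$, the variable $\kappa Y^\lambda/\eta$ is the average over $v$ of
$$Z(v)=J(v)\,I_\lambda(v,x)\,\xi_n\,\big((1+n)/h\big)^{-1/2}.$$
Given $\tau_N$, $v$ and $x$, the variable $n$ takes each value smaller than the length of the path with probability at most $\lambda/h$. Hence (11) and (13) give $\mathbb EZ^{3/2}\leq C_\lambda$.

We may therefore replace the average by an empirical average over $k$ further uniform points. The $L^1$ error tends to $0$ as $k\to\infty$, uniformly in $N$. By (11) again, replacing $\xi_n$ by $\xi_R$ costs at most $C_\lambda\sup_{n\geq R}\|\xi_n-\xi_R\|_2+o(1)$. Now apply Proposition 1, and let $k$ and $R$ tend to infinity. By the law of large numbers,
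$$\frac{Y^\lambda}\eta\xrightarrow{(d)}\int\frac{J(v)I_\lambda(v,x)}{\sqrt{n_\lambda(v,x)}}\,\mu(\mathrm dv).$$
This holds jointly over finitely many choices of $(x,x',J,\lambda)$, and the means converge too.

Steps 1 and 2, with Fatou's lemma, show that these integrals are Cauchy in $L^1$ as $\lambda\to\infty$, and that the two limits can be exchanged. For $J=1$ the mean of $Y^\lambda$ does not depend on $\lambda$. Taking $\lambda=0$ shows that the limiting height has mean $\mathbb E[d_{\mathcal S}(x_1,x_2)^{-1/2}]>0$. ∎

For Cayley trees, $h=\sqrt{2N}$, $\kappa=1/\Gamma(1/2)$, and the last mean is $\Gamma(3/4)$. This agrees with the mean height computed in [9].

### 4.2 Small subtrees are short

Let $\Lambda_\varepsilon(x)=\#\{v\preceq x:|D(v)|\leq\varepsilon N\}$.

**Proposition 3.** *There is $\zeta>0$ such that $\mathbb E\max_x\Lambda_\varepsilon(x)\leq C\eta\,\varepsilon^\zeta$ for all $\varepsilon\in[h^{-2/3},1]$.*

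*Proof.* Take $\zeta=\min\big(\frac1{16},\frac{\alpha-1}{4\alpha}\big)$. For uniform $v,v',x$, let $\mathcal B$ be the event that $v,v'\preceq x$ and $|D(v)|,|D(v')|\leq\varepsilon N$. We first prove that
$$\mathbb P(\mathcal B)\leq Ch^{-1}\varepsilon^{1+2\zeta},\qquad\text{that is,}\qquad\mathbb E\Lambda_\varepsilon(x)^2\leq C\eta^2\varepsilon^{1+2\zeta}.\tag{15}$$
The case $S>\varepsilon^{-3/4}$ is covered by Lemma 4. Put $\lambda_0=\varepsilon^{-(1-1/\alpha)}$. The remaining cases are $S\leq\lambda$ with $\lambda=\lambda_0$, and $S\in(\lambda/2,\lambda]$ with $\lambda=2^j\lambda_0\leq2\varepsilon^{-3/4}$, $j\geq1$. Fix one of them, and put
$$y=\frac1{\varepsilon\lambda}\in\big[\tfrac12,\varepsilon^{-1/\alpha}\big].$$

Call a side tree *charged* if it is attached at the centre, on arm $3$, or on the inner half of an arm $i\in\{1,2\}$ with $S_i\leq\lambda$. Seen from $v$ or from $v'$, a charged tree lies beyond a mark at most $\lambda$. Its edges of mark larger than $\lambda$ are then not records. On $\mathcal B$, the vertices they join to the skeleton belong to $D(v)\cup D(v')$, so there are at most $2\varepsilon N$ of them in total.

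Apply Lemma 3(3) with $\chi=\exp(-|\mathcal T^\lambda|/(\varepsilon N))$ for charged trees and $\chi=\exp(-|\mathcal T|/N)$ for the others. On $\mathcal B$ their product is at least $e^{-3}$. By Lemma 2 we can take $u_i=cy/b$ and $u_i=c/b$ respectively. Let $L'$ be the charged load and $L_{12}$ the load on arms $1$ and $2$, centre excluded, so that $L\leq L'+L_{12}$. The side trees contribute to (4) at most
$$\frac CN\,\frac Lb\,e^{-c(yL'+L)/b}\leq\frac CN\Big(\frac1y+1\wedge\frac{L_{12}}b\Big)e^{-c'yL'/b}.$$

We now sum over skeletons. By (5) and (6), arm $3$ and the centre contribute at most $C(b/y)^{\alpha-1}(b/y)^{2-\alpha}=Cb/y$.

Arm $i\in\{1,2\}$ carries the factor $\omega_i$, because the records of its outer half are independent of $S_i$. Averaging over $S_i$ gives a second factor, whose $L^q$ norms are at most $C_qe^{-c_q\lambda\ell_i/h}$. Indeed:

- if $j\geq1$, this factor is $\mathbb P(S_i>\lambda/2)$;
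- if $\lambda=\lambda_0$, either $S_i>\lambda$ or the inner half is charged, and (5) applies with $y^{\alpha-1}=\lambda_0$.

By Hölder's inequality, (5) and (13), arms $1$ and $2$ together contribute at most
$$C\sum_{\ell_1,\ell_2}\frac{e^{-c\lambda(\ell_1+\ell_2)/h}}{\sqrt{(1+\ell_1)(1+\ell_2)}}\Big(\frac1y+\sqrt{\frac{1+\ell_1+\ell_2}h}\Big)\leq\frac{Ch}\lambda\Big(\frac1y+\lambda^{-1/2}\Big).$$
The denominator in (4) is of order $N/b$. The case under consideration thus has probability at most
$$C\,\frac b{N^2}\cdot\frac by\cdot\frac h\lambda\Big(\frac1y+\lambda^{-1/2}\Big)\leq Ch^{-1}\varepsilon\,\big(\varepsilon\lambda+\lambda^{-1/2}\big).$$
Summing over $\lambda$ proves (15).

The vertices with $\varepsilon N/2<|D(v)|\leq\varepsilon N$ form disjoint ancestral segments, and each ancestral line meets at most one of them. If such a segment has $\ell$ vertices, more than $\varepsilon N/2$ vertices $x$ satisfy $\Lambda_\varepsilon(x)\geq\ell$. By (15), the longest segment has mean squared length at most $C\eta^2\varepsilon^{2\zeta}$. Sum the resulting first moment bounds over $\varepsilon,\varepsilon/2,\dots$ down to $h^{-2/3}$. The smaller scales contribute at most $Nh^{-2/3}\leq C\eta\varepsilon^{1/4}$ vertices. ∎

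We can now conclude for distances and masses. There are at most $1/\varepsilon$ minimal subtrees $D(v)$ of size larger than $\varepsilon N$, and a large sample meets them all with high probability. By Proposition 3, the height of $P_N/\eta$ is tight, and $P_N/\eta$ is Hausdorff-close to the subtree spanned by the root and a large sample, uniformly in $N$. Its covering numbers are then tight, so the empirical measure of the sample is also Prokhorov-close to $\mu_N$.

The sampled subtrees converge by Proposition 2. Hence $(P_N,d/\eta,\mu_N)$ converges in the Gromov–Hausdorff–Prokhorov sense, jointly with the sampled points and the data of Propositions 1 and 2. The limit is the measured tree underlying $\mathcal P_\alpha$, and this proves Theorem 2.

## 5 Convergence of the flux

Let $\varphi_\lambda(v)\leq\varphi(v)$ count the cars of mark at most $\lambda$ that visit $v$. When $\alpha<2$, a single vertex can receive of order $b$ cars, so $\varphi_\lambda$ need not approximate $\varphi$ uniformly. We show that the two hypographs are nevertheless close.

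### 5.1 The flux cannot drop quickly

We use the random walk carried by an ancestral line, which also appears in [11, 10]. Let $\mathbf Q$ give weight $w(\mathfrak t)$ to each pair formed by a nearly parked tree $\mathfrak t$ and a vertex $x$. By (1), $\mathbf Q$ is a probability measure under which the size has the law of $|\mathcal T|$. Given size $N$, it is the law of $P_N$ with a uniform vertex.

A *block* is a nearly parked tree with one unused in-leg. By the bijection of Section 2.1, $w$ is a probability measure on blocks, under which the size has the law of $|\mathcal T_-|$.

From a vertex to its parent, $\varphi$ decreases by at most one. Cut the ancestral line of $x$ where $\varphi$ first takes the values $\varphi(x)-1,\dots,0$. This decomposes the complement of $D(x)$ bijectively into $\varphi(x)$ blocks. Under $\mathbf Q$ they are i.i.d. given $D(x)$.

A *step* of the ancestral line consists of a vertex, a distinguished in-leg, and the filled subtrees at its other in-legs. A block is a step followed by a number of blocks determined by that step. Hence the steps also have total weight one. Thus, under $\mathbf Q$, the flux along the line is a random walk with increments at least $-1$, stopped at $0$.

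This walk reaches $0$ almost surely, so its increments have nonpositive mean and it is a nonnegative supermartingale. Since $\mathbb P(K\geq2)>0$, the integrability of the increments also gives $\mathbf Q[\varphi(x)]<\infty$.

**Lemma 5.** *For each $\varepsilon'>0$ there is $\delta'>0$ such that the following holds with probability at least $1-\varepsilon'$ for large $N$. Whenever $u\preceq v$ and $d(u,v)\leq\delta'\eta$, we have $\varphi(v)\leq\varphi(u)+\varepsilon'b$.*

*Proof.* Let $\mathfrak h$ be the number of steps in a block. Propositions 1 and 2 give $\mathbf Q(H(x)>t)\geq ct^{-1/(\alpha\beta)}$ for $t\geq1$. On the other hand, $\mathbf Q[H(x)\wedge t]\leq\mathbf Q[\varphi(x)]\,\mathbb E[\mathfrak h\wedge t]$. Therefore $\mathbb Ee^{-\mathfrak h/t}\leq1-ct^{-1/(\alpha\beta)}$.

Fix $\delta\in(0,1]$ and put $p=\lceil\sqrt\delta\,b\rceil$. Since $\eta^{1/(\alpha\beta)}\asymp b$ and $\alpha\beta\leq3/2$,
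$$\mathbb P(\mathfrak h_1+\dots+\mathfrak h_p\leq\delta\eta)\leq C\exp(-c\delta^{-1/6}).$$

Call $v$ *$\delta$-steep* if it has an ancestor $u$ with $d(u,v)\leq\delta\eta$ and $\varphi(v)-\varphi(u)\geq4p$. Suppose that $x$ has a $\delta$-steep ancestor. Then, for some $j\in p\mathbb Z_+$, the walk completes a downcrossing of $[j+2p,j+3p]$, and the next $p$ blocks have at most $\delta\eta$ steps in total.

The mean number of these downcrossings is at most $\mathbf Q[\varphi(x)]/p$. By Lemma 3(2), the last $j+p$ blocks bring the total size to $N$ with probability at most $C(j+p)^{-\alpha}$. Sum over $j$ and divide by $\mathbb P(|\mathcal T|=N)$. In $P_N$, we obtain
$$\mathbb P(x\text{ has a $\delta$-steep ancestor})\leq CbNp^{-1-\alpha}e^{-c\delta^{-1/6}}\leq C\delta^{-3/2}e^{-c\delta^{-1/6}}.\tag{16}$$

Consider the dyadic numbers $\varepsilon\in[h^{-2/3},\varepsilon_0]$. If $\varepsilon_0$ is small, the following hold for all of them with probability close to one:

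- $\max\Lambda_\varepsilon\leq\varepsilon^{\zeta/2}\eta$, by Proposition 3;
- no vertex with $|D(v)|>\varepsilon N/2$ is $\varepsilon^{\zeta/2}$-steep, by (16) multiplied by $2/\varepsilon$;
- for the smallest $\varepsilon$, no vertex at all is $\varepsilon^{\zeta/2}$-steep, by (16) multiplied by $N$.

Take $\delta'=\varepsilon_0^{\zeta/2}$. Cut the segment from $v$ to $u$ where $|D|$ first exceeds each $\varepsilon N$. Adding the drops of the flux over the resulting portions gives $\varphi(v)-\varphi(u)\leq C\varepsilon_0^{\zeta/4}b+O(\log N)$. ∎

Next, the pieces are short. Suppose that $d(v,R_\lambda(v))>\delta'\eta$ for some $v$, and that $\max\Lambda_\varepsilon\leq\delta'\eta/2$. Then more than $\varepsilon N$ vertices have at least $\delta'\eta/2$ ancestors in a common piece. By (14), this has probability at most $C\lambda^{-3/2}/(\varepsilon\delta'^2)$.

So, for $\lambda$ large, with high probability all $v$ satisfy
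$$d(v,R_\lambda(v))\leq\delta'\eta,\qquad\varphi_\lambda(v)\leq\varphi(v)\leq\varphi_\lambda(R_\lambda(v))+\varepsilon'b.\tag{17}$$
Here we used that $\varphi=\varphi_\lambda$ at the root of a piece. The rescaled hypographs of $\varphi$ and $\varphi_\lambda$ are therefore close. There are $O_{\mathbb P}(b)$ marks at most $\lambda$, so (17) also gives $\max\varphi=O_{\mathbb P}(b)$.

### 5.2 The last cars

Let $V_-$ be the set of vertices of type $-$ in $\tau_N$, rooted at $x_0$. By Proposition 1, $|V_-|/N\to\vartheta$ in probability. The next formula resembles that for distances in the cut-tree [5].

**Lemma 6.** *For fixed $\lambda>0$,*
$$\max_v\Big|\varphi_\lambda(v)-\frac1h\int_0^\lambda|D_t(v)\cap V_-|\,\mathrm dt\Big|=o_{\mathbb P}(b).$$

*Proof.* Fix $\tau_N$ and $v$, and reveal the marks in order of distance from $v$. Let $N_t(v)$ count the edges pointing away from $v$ whose tail lies in $D_t(v)$. By Lemma 1,
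$$\varphi_\lambda(v)-\frac1h\int_0^\lambda e^{-t/h}N_t(v)\,\mathrm dt$$
is the final value of a martingale. Its increments are bounded by $1$ and its predictable variance by $\lambda N/h$. Freedman's inequality and a union bound show that it is $O_{\mathbb P}(\sqrt{b\log N})$, uniformly in $v$.

The set $D_t(v)$ is connected in $\tau_N$. An edge counted in $N_t(v)$ that leaves this set either has mark at most $\lambda$ or is a car visiting $v$. There are $O_{\mathbb P}(b)$ such edges. The other edges correspond to the vertices of $D_t(v)\cap V_-$, except along the path from $v$ to $x_0$. By (11) and a union bound, $\tau_N$ has diameter $o_{\mathbb P}(N)$. Thus $N_t(v)=|D_t(v)\cap V_-|+o_{\mathbb P}(N)$, uniformly in $v$ and $t\leq\lambda$. ∎

**Lemma 7.** *For each $\delta>0$ there is $\varepsilon>0$ such that, with probability at least $1-\delta$ for large $N$, some vertex $u$ satisfies*
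$$H(u)\leq\delta\eta,\qquad|D(u)|\geq(1-\delta)N,\qquad\varphi(u)\geq\varepsilon b.$$

*Proof.* Take $u=R_s(x)$ with $x$ uniform and $s$ small. By (11), $\mathbb E[N-|Q_s(x)|]\leq CsN$. The height $H(u)$ counts the ancestors of $x$ outside $Q_s(x)$, so (11) and (13) give $\mathbb EH(u)\leq Cs\eta$. Finally, $D_t(u)\supset Q_s(x)$ for $t\leq s$. Lemma 6 then gives $\varphi(u)\geq csb$ with probability close to one. ∎

*Proof of Theorem 1.* We normalise the flux by $\vartheta N/h=c'_\pi N^{1/\alpha}$. Let $\Gamma_s(x)$ be the segment of $P_N$ from $x$ to $R_s(x)$, so that $x\in D_s(v)$ if and only if $v\in\Gamma_s(x)$. Let $x_1^-,\dots,x_k^-$ be the first $k$ sample points lying in $V_-$. For $\lambda/\delta$ an integer, put
$$g(v)=\frac\delta k\sum_{i=1}^k\sum_{j=1}^{\lambda/\delta}\mathbf 1_{v\in\Gamma_{j\delta}(x_i^-)}.$$

The integrand in Lemma 6 is monotone in $t$, so Riemann sums approximate its integral uniformly in $v$. For fixed $t$, any two sets $D_t(v)$ are nested or disjoint. They form a class of Vapnik–Chervonenkis dimension at most two, so their empirical masses converge uniformly in $v$ and $N$. Together with (17), this shows that the hypograph of $g$ is arbitrarily close in probability to that of the normalised flux. One chooses first $\lambda$ large, then $\delta$ small, then $k$ large.

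By Helly's property for subtrees, the hypograph of $g$ is the union of the base tree and of the sets
$$\Big(\bigcap_{\Gamma\in\mathcal J}\Gamma\Big)\times\big[0,\delta|\mathcal J|/k\big],$$
where $\mathcal J$ runs over the families of our segments that meet pairwise. Such an intersection runs from the common ancestor of the upper ends to the highest of the lower ends. It depends continuously on the variables of Proposition 2.

Moreover, $\Gamma_s(x)$ meets $\Gamma_{s'}(x')$ if and only if $x\wedge x'\in Q_s(x)\cap Q_{s'}(x')$. By Lemma 1(3) and Proposition 1, the collection of families $\mathcal J$ converges jointly with these variables. Hence the rescaled tree decorated by $g$ converges in law.

In the limit, the types of the sample points are independent of the other data, which are exchangeable. The limit law thus depends only on $(\alpha,\lambda,\delta,k)$. These laws form a Cauchy family, by the approximation above. By completeness they converge to a law depending only on $\alpha$, which is the limit of the decorated trees $P_N$.

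Lemma 7 shows that the limiting decoration is almost surely nonzero. Since the root has flux $0$, Lemma 5 then shows that the limiting height is almost surely positive. ∎

## 6 The Brownian growth-fragmentation tree

By universality, it suffices to identify the limit for one law. Let $K+A$ take the values $1,2,3$ with probabilities $\frac35,\frac15,\frac15$, and let $K$ be conditionally binomial with parameter $\frac12$. Then $\rho=r_\pm^2=\frac12$, and $(H_2)$ holds. Let $\mathbb P_p$ be the law proportional to $w$ on filled trees with root flux $p$.

We use [10, Theorem 4]. It states that, under the critical Boltzmann law with root flux $p\to\infty$, a fully parked tree converges to $\mathcal G_1$ in our topology. Distances, flux and counting measure are divided by constant multiples of $p^{3/2}$, $p$ and $p^2$.

Our law $\mathbb P_p$ is the Boltzmann law of [10] with one spot per edge. It is critical because, by (1) and Proposition 1, the weight of size $N$ is asymptotic to $CN^{-5/2}$. The standing assumptions of [10] hold:

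- degrees and arrivals are bounded, and branching is allowed;
- all fluxes occur, and the flux can move by $\pm1$ along an edge;
- the dominant singularity is unique. Indeed, without their types, the trees $\mathcal T_\pm$ have offspring law $(\frac38,\frac28,\frac38)$, and their size generating function is singular only at $1$ and $-2$.

The mass of $\mathcal G_1$ has a positive density on $(0,\infty)$, see [3]. So, for $p=\lfloor\varepsilon\sqrt N\rfloor$, the law $\mathbb P_p(\,\cdot\mid\text{size}>N)$ converges after rescaling to that of $\mathcal G_{c\varepsilon}$ conditioned to have mass larger than $1$.

*Proof of Theorem 3.* Sample a tree $P$ under $\mathbb P_0(\,\cdot\mid\text{size}>N)$. Then $|P|/N$ converges to a Pareto variable. Rescaled by its own size, $P$ converges to $\mathcal P_2$ by Theorem 1.

From a vertex to a child, the flux increases by at most one. The first vertices of flux at least $p$ along the branches therefore have flux exactly $p$. Under $\mathbb P_0$, given the rest of the tree, their subtrees are independent with law $\mathbb P_p$. On the event that one of them has size larger than $N$, the first such subtree $P'$ has law $\mathbb P_p(\,\cdot\mid\text{size}>N)$. It remains to show that, for small $\varepsilon$ and large $N$, with high probability $P'$ exists and is close to $P$.

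Fix $\lambda$ large and then $\delta$ small. Take $u$ as in Lemma 7, and $\varepsilon$ so small that $\varphi(u)\geq p$. Let $u'$ be the first vertex of flux $p$ on the way from the root to $u$. Then $|D(u')|\geq(1-\delta)|P|$, so $P'=D(u')$ with high probability.

A vertex $v\notin P'$ is of one of two kinds.

- It is a strict ancestor of $u'$. Then its height is at most $\delta\eta$ and its flux is less than $p$.
- It satisfies $|D(v)|\leq\delta|P|$. Then $H(v)\leq\delta\eta+\max\Lambda_\delta$, and Lemma 6 gives $\varphi_\lambda(v)\leq C\lambda\delta b+o_{\mathbb P}(b)$.

Here $\eta$ and $b$ are taken at size $|P|$. If $v\notin P'$ then $R_\lambda(v)\notin P'$, so (17) extends these bounds from $\varphi_\lambda$ to $\varphi$. With Proposition 3, we conclude that $P\setminus P'$ has small rescaled mass, height and flux. Letting $N\to\infty$ and then $\varepsilon\to0$ proves the theorem. ∎

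## 7 Conclusion and perspectives

The couplings of [9, 8] match the vertex sets of parked clusters with those of graph components, but not their distances. Records recover the missing information. A path of the oriented tree has length of order $h$, and one of its ends is an ancestor of the other with probability of order $h^{-1/2}$. This gives the height $N/\sqrt h$ in every universality class. Along the way, (1) and Proposition 1 show that the weight of the clusters of size $N$ is asymptotic to $CN^{-2-1/\alpha}$, which extends the exponent of [7] to all laws satisfying $(H_\alpha)$.

For $\alpha<2$ we have constructed $\mathcal P_\alpha$ from the stable tree, but we have not identified it with a self-similar Markov tree. The exponents suggest that it is the volume-conditioned version of the tree associated in [4] with the spectrally negative stable process of index $(\alpha+1)/2$, and that its Hausdorff dimension is $2\alpha/(\alpha+1)$. The argument of Section 6 reduces this identification to a large-flux limit theorem, including the counting measure, for a single law in each class.
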